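\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb, amsmath, amsthm, cite}
\numberwithin{equation}{section}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\qtq}[1]{\quad\text{#1}\quad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{prop}{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Blowup for generalized KdV]{Finite time blowup for the generalized KdV equation with exponential nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove a blowup criterion of Glassey type for generalized KdV equations with convex, exponentially growing nonlinearity, and show that fast solitons form a sharp threshold between global existence and finite time blowup. The proof rests on a virial functional that is cubic in the solution and bounded in terms of the mass alone.
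\end{abstract}

\maketitle

\section{Introduction}

We study real-valued solutions of the generalized Korteweg--de Vries equation
\begin{equation}\label{gkdv}
\begin{cases}
\partial_t u+\partial_x\bigl(\partial_x^2u+f(u)\bigr)=0,\\
u|_{t=0}=u_0\in H^1(\R),
\end{cases}
\end{equation}
under the following assumptions:
\begin{itemize}
\item[(A1)] $f\in C^\infty(\R)$ is convex and $f(0)=f'(0)=0$.
\item[(A2)] There exist $\alpha,a,b>0$ such that $f(s)>0$ and $as^\alpha\le sf'(s)/f(s)\le bs^\alpha$ for all large $s>0$.
\end{itemize}
Examples are $e^s-1-s$, $\cosh s-1$, $e^{s^2}-1$, and $s^{2j}e^{s^2}$ with $j\geq1$ an integer. The first of these is the equation $u_t+u_{xxx}+e^uu_x=0$ in a moving frame. With $F(s)=\int_0^sf$, the flow preserves the mass and the energy,
\[
M[u]=\int u^2\,dx,\qquad E[u]=\int\{\tfrac12u_x^2-F(u)\}\,dx.
\]
For each speed $\omega>0$ there is a soliton $Q_\omega(x-\omega t)$, where $Q_\omega$ is the positive, even, decaying solution of
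\[
Q_\omega''-\omega Q_\omega+f(Q_\omega)=0.
\]

For the focusing nonlinear Schr\"odinger equation (NLS), Glassey's virial argument \cite{Glassey} deduces finite time blowup from an inequality on the conserved quantities. It is a long-standing problem to find such a criterion for equations of the form \eqref{gkdv}, and to show that their unstable solitons are unstable by blowup. We do both for the class above.

\begin{theorem}\label{T} Assume \textup{(A1)} and \textup{(A2)}, and let $N\geq1$. There exists $\omega_0=\omega_0(f,N)\geq1$ with the following property. Let $\omega\geq\omega_0$, and let $u_0\in H^1$ satisfy $M[u_0]\le\omega^N$ and
\begin{equation}\label{below}
E[u_0]+\tfrac\omega2M[u_0]<E[Q_\omega]+\tfrac\omega2M[Q_\omega].
\end{equation}
Let $u$ be the solution to \eqref{gkdv}, with maximal lifespan $(T_-,T_+)$. Then $\sup u_0\neq Q_\omega(0)$, and:
\begin{itemize}
\item[(i)] If $\sup u_0<Q_\omega(0)$, then $u$ is global and bounded in $H^1$.
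\item[(ii)] If $\sup u_0>Q_\omega(0)$, then both $T_-$ and $T_+$ are finite. Moreover,
\[
\lim_{t\to T_\pm}\sup_x u(t,x)=+\infty\qtq{and}\int_{T_-}^{T_+}\|u_x(t)\|_{L^2}^2\,dt<\infty.
\]
\end{itemize}
\end{theorem}

The data need not have a sign, decay at any rate, or lie near a soliton. In particular, we obtain the following two statements.

\begin{corollary}\label{C} Assume \textup{(A1)} and \textup{(A2)}.
\begin{itemize}
\item[(a)] For every $\eps>0$ there is $C_\eps>0$ such that all $H^1$ solutions with
\[
E[u_0]<-C_\eps M[u_0]\bigl(1+M[u_0]\bigr)^\eps
\]
blow up in finite time in both time directions.
\item[(b)] Let $\omega$ be sufficiently large. The solution with data $\mu Q_\omega$ is global if $0<\mu\le1$, and blows up in finite time in both time directions if $1<\mu\le2$.
\end{itemize}
\end{corollary}

Negative energy alone does not suffice in (a), because slow solitons have negative energy when $f''(0)>0$.

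We do not settle the corresponding problem for pure powers, and Remark~\ref{Powers} explains the obstruction. For even powers the method gives the following weaker conclusion.

\begin{theorem}\label{T:power} Let $f(s)=s^p$ with $p\geq10$ even, and let $\omega>0$. If $u_0\in H^1$ satisfies \eqref{below} and $\sup u_0>Q_\omega(0)$, then there exists $t\in[0,T_+)$ such that
\[
\sup_x u(t,x)>\tfrac p7\,\omega^{\frac1{p-1}}=\tfrac p7\bigl(\tfrac2{p+1}\bigr)^{\frac1{p-1}}Q_\omega(0).
\]
\end{theorem}

We next place these results in context. Bona, Souganidis, and Strauss \cite{BSS} gave a criterion for the orbital instability of solitons of KdV type equations, which applies to all powers $p>5$. Numerical experiments indicate that the instability ends in a singularity \cite{BDKM, KP}. For the mass-critical power $p=5$, Merle \cite{Merle} proved that negative energy solutions with mass near that of the soliton blow up in finite or infinite time. Martel and Merle \cite{MM} obtained finite time blowup under an additional decay assumption, and the dynamics near the soliton were described in \cite{MMR}. For $p$ slightly larger than $5$, Koch \cite{Koch} constructed self-similar profiles and Lan \cite{Lan} proved stable self-similar blowup. These blowup theorems are all perturbative, in that the solution remains near a known profile. To our knowledge, no sufficient condition for blowup that applies to data of arbitrary size and shape has been published for any equation of the form \eqref{gkdv}. A recent discussion of the supercritical problem can be found in \cite{FM}.

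More is known on the other side of the threshold. Global existence below the ground state for $p>5$ is proved in \cite{FLP}, and Theorem~\ref{T}(i) is an elementary statement of the same kind. Tao \cite{Tao} found a monotonicity formula for the defocusing equation by comparing the centers of mass and energy. It has recently been used to prove scattering in part of the subthreshold region for focusing supercritical powers \cite{Super}. Nonlinear versions of it give scattering below the ground state when $p=5$ \cite{ZLL, Crit}.

Our functional pairs the mass density with the conserved density $u$ instead of the energy density. It is a truncation of
\[
\tfrac12\iint\operatorname{sgn}(x-y)\,u(x)^2u(y)\,dx\,dy.
\]
Interaction functionals built from two conservation laws are classical in compensated compactness \cite{Tartar}. They have been used to prove regularity estimates for Burgers type equations \cite{GP} and a priori bounds for the Kuramoto--Sivashinsky equation \cite{GJO}. What is new here is the coercivity of the time derivative above the soliton, Proposition~\ref{P}. Its proof follows the pattern of Berestycki and Cazenave \cite{BC} for NLS, with dilations replaced by a nonlinear deformation that preserves the mass. The use of invariant sets goes back to Payne and Sattinger \cite{PS}, and the truncation of a virial functional to remove decay assumptions to Ogawa and Tsutsumi \cite{OT}.

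Section~\ref{S:notation} contains the local theory and some elementary facts about $f$ and $Q_\omega$. In Section~\ref{S:Proof} we derive the virial identity and deduce Theorem~\ref{T} and Corollary~\ref{C} from Proposition~\ref{P}. Section~\ref{S:P} proves that proposition and, by the same argument, Theorem~\ref{T:power}.

\section{Notation and preliminaries}\label{S:notation}

The notation $A\lesssim B$ means $A\le CB$ with $C$ depending only on $f$ and $N$, and $A\sim B$ means $A\lesssim B\lesssim A$. Integrals without limits are over $\R$. Unless (A2) is mentioned, we assume in this section only (A1) and that $f(s)/s\to\infty$ as $s\to+\infty$. Even powers are therefore included.

We use the local theory of Kenig, Ponce, and Vega \cite{KPV1, KPV2}.

\begin{lemma}[Local theory]\label{L:LWP} For each $u_0\in H^1$ there is a maximal solution $u\in C((T_-,T_+);H^1)$ to \eqref{gkdv}. It conserves mass and energy. If $T_\pm$ is finite, then $\|u_x(t)\|_{L^2}\to\infty$ as $t\to T_\pm$.
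\end{lemma}

These references treat powers, but the contraction argument of \cite{KPV1} applies to every smooth $f$ with $f'(0)=0$. Indeed, for $T\le1$ the Airy group maps $H^1$ boundedly into the space $X_T$ with norm
\[
\|u\|_{L_T^\infty H_x^1}+\|u\|_{L_x^2L_T^\infty}+\|u_x\|_{L_T^4L_x^\infty}+\|u_{xx}\|_{L_x^\infty L_T^2}.
\]
We have $\partial_x^2f(u)=f'(u)u_{xx}+f''(u)u_x^2$, and $|f'(u)|\le C|u|$ for bounded $u$. Hence $u\mapsto\partial_xf(u)$ is Lipschitz from bounded subsets of $X_T$ into $L_T^2H_x^1$, and the Duhamel term gains a factor $T^{1/2}$. Uniqueness is understood in this class.

The following auxiliary functions will appear throughout:
\[
\gamma(s)=\frac{F(s)}{s^2},\qquad g(s)=sf(s)-2F(s),\qquad h(s)=sg(s),\qquad k(s)=sg'(s)-g(s).
\]
They are smooth and vanish at $s=0$, as does $g'=sf'-f$. Differentiation gives
\begin{equation}\label{ids}
\gamma'=s^{-3}g,\qquad g''=sf'',\qquad k'=s^2f''.
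\end{equation}
By (A1), $f\geq0$ and $g'\geq0$. Thus $F$ and $g$ have the sign of $s$, the function $\gamma$ is nondecreasing, $h\geq0$ on $\R$, and $k\geq0$ on $[0,\infty)$. If $s>0$ and $f(s)>0$, then $g(s)$ and $g'(s)$ are strictly positive.

\begin{lemma}\label{L:f} For all $s\in\R$,
\begin{equation}\label{f1}
|sf(s)|+|F(s)|\lesssim h(s)+s^2.
\end{equation}
If \textup{(A2)} holds, then for all large $s>0$,
\begin{equation}\label{f2}
\log f\sim\log F\sim s^\alpha,\qquad sf\sim s^\alpha F,\qquad h\gtrsim s^{1+\alpha}F,\qquad s^2k\gtrsim s^{1+\alpha}h.
\end{equation}
\end{lemma}

\begin{proof} The bound \eqref{f1} is clear for $|s|\le1$. Let $|s|>1$ and let $\pm$ be the sign of $s$. By \eqref{ids}, $t\mapsto|g(\pm t)|$ is convex on $[0,\infty)$, so $|g(\pm t)|\le t|g(s)|/|s|$ for $0\le t\le|s|$. Integrating $\gamma'$ from $\pm1$ to $s$ gives $|\gamma(s)|\le|\gamma(\pm1)|+|g(s)|/|s|$. This is the bound for $F$. The bound for $sf$ follows from $|sf|\le|g|+2|F|$ and $|g|\le h$.

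Now assume (A2) and let $s$ be large. Integrating $f'/f$ gives $\log f\sim s^\alpha$. Since
\[
(s^{1-\alpha}f)'=s^{-\alpha}\bigl(sf'+(1-\alpha)f\bigr)\sim f,
\]
we get $F\sim s^{1-\alpha}f$, and so $\log F\sim s^\alpha$. It follows that $\frac12s^2f\le h\le s^2f$, which gives the third estimate. The last one follows from $k=s^2f'-2sf+2F\geq(as^\alpha-2)sf$.
\end{proof}

For $\omega>0$ we define
\[
G_\omega(s)=\tfrac\omega2s^2-F(s),\qquad S_\omega[u]=E[u]+\tfrac\omega2M[u]=\int\{\tfrac12u_x^2+G_\omega(u)\}\,dx.
\]
There is a unique $q=q(\omega)>0$ with $2\gamma(q)=\omega$, and $q\to\infty$ as $\omega\to\infty$. We have $G_\omega\geq0$ on $(-\infty,q]$, $G_\omega>0$ on $(0,q)$, and $G_\omega'(q)=-g(q)/q<0$. The soliton is the homoclinic orbit $(Q_\omega')^2=2G_\omega(Q_\omega)$ with $Q_\omega(0)=q$. Consequently,
\begin{equation}\label{d}
d=d(\omega):=S_\omega[Q_\omega]=2\int_0^q\sqrt{2G_\omega(s)}\,ds\le\sqrt\omega\,q^2=q\sqrt{2F(q)}.
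\end{equation}

\begin{lemma}[Barrier]\label{L:barrier} If $u\in H^1$ and $\sup u=q$, then $S_\omega[u]\geq d$.
\end{lemma}

\begin{proof} Since $G_\omega(u)\geq0$, we have $S_\omega[u]\geq\int|u_x|\sqrt{2G_\omega(u)}\,dx$. On each side of a maximum point, $u$ takes every value in $(0,q)$. Now use \eqref{d}.
\end{proof}

Along a solution, $S_\omega$ is constant and $\sup_xu(t,x)$ is continuous in $t$. The flow therefore preserves the set
\[
\B_\omega=\{u\in H^1:\ S_\omega[u]<d,\ \sup u>q\},
\]
and also the set where $S_\omega[u]<d$ and $\sup u<q$. Finally, the monotonicity of $\gamma$ gives
\begin{equation}\label{amp}
\|u_x\|_{L^2}^2\le2E[u]+2\gamma(\sup u)M[u]\qtq{for all}u\in H^1.
\end{equation}

\section{The proof of Theorem~\ref{T}}\label{S:Proof}

Lemma~\ref{L:barrier} shows that $\sup u_0\neq q$. If $\sup u_0<q$, then $G_\omega(u(t))\geq0$ throughout the lifespan, so that $\|u_x(t)\|_{L^2}^2<2d$. Together with Lemma~\ref{L:LWP}, this proves part (i).

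For part (ii), we fix a length $R>0$ and introduce the kernels
\[
K_R(x)=\tfrac12\operatorname{sgn}(x)e^{-|x|/R},\qquad\kappa_R(x)=\tfrac1{2R}e^{-|x|/R},
\]
which are related by $K_R'=\delta_0-\kappa_R$. Our virial functional is
\[
\Phi_R[u]=\int u^2\,(K_R*u)\,dx.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{bounded}
|\Phi_R[u]|\le\tfrac12R^{\frac12}M[u]^{\frac32}\qtq{and}\|\kappa_R*u\|_{L^\infty}\le\tfrac12R^{-\frac12}M[u]^{\frac12}.
\end{equation}
The main term in the time derivative of $\Phi_R$ is
\[
J[u]=\int\{h(u)-3uu_x^2\}\,dx=\int\{u^2f(u)-2uF(u)-3uu_x^2\}\,dx.
\]

\begin{lemma}[Virial identity]\label{L:virial} Assume \textup{(A1)}, and let $u$ be a solution as in Lemma~\ref{L:LWP}. Then
\begin{equation}\label{virial}
\begin{aligned}
\tfrac{d}{dt}\Phi_R[u]=J[u]&+\int(\kappa_R*u)\{3u_x^2-2uf(u)+2F(u)\}\,dx\\
&+\int u^2\,\bigl(\kappa_R*f(u)\bigr)\,dx.
\end{aligned}
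\end{equation}
In particular, there exists $C_0$, depending only on $f$, $M[u_0]$, and $E[u_0]$, such that
\begin{equation}\label{virial2}
\tfrac{d}{dt}\Phi_R[u]\geq J[u]-C_0R^{-\frac12}\Bigl(1+\int h(u)\,dx\Bigr).
\end{equation}
\end{lemma}

\begin{proof} Suppose first that $v_t+v_{xxx}+\varphi_x=0$, where $v$ and $\varphi$ are continuous in time with values in every Sobolev space $H^m$. Set $V=K_R*v$. Then
\[
V_x=v-\kappa_R*v\qtq{and}V_t=-V_{xxx}-(\varphi-\kappa_R*\varphi).
\]
We also have $(v^2)_t=-(v^2)_{xxx}+3(v_x^2)_x-2v\varphi_x$. When we differentiate $\int v^2V\,dx$, the two terms with three derivatives cancel after integration by parts. This leaves
\begin{equation}\label{forced}
\tfrac{d}{dt}\Phi_R[v]=-3\int v_x^2V_x\,dx-2\int vV\varphi_x\,dx-\int v^2(\varphi-\kappa_R*\varphi)\,dx.
\end{equation}
The right-hand side is a continuous function of $(v,\varphi)\in H^1\times H^1$. Both $u$ and $f(u)$ are continuous in time with values in $H^1$. We apply \eqref{forced} to their spatial mollifications, integrate in time, and pass to the limit. This shows that \eqref{forced} holds with $v=u$ and $\varphi=f(u)$.

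Since $u\,\partial_xf(u)=\partial_x\{uf(u)-F(u)\}$, the second term in \eqref{forced} then equals $2\int\{uf(u)-F(u)\}V_x\,dx$. Substituting $V_x=u-\kappa_R*u$ gives \eqref{virial}.

The last term in \eqref{virial} is nonnegative, because $f\geq0$. The middle term is bounded using \eqref{bounded}, \eqref{f1}, and $\int u_x^2\,dx=2E[u_0]+2\int F(u)\,dx$. This yields \eqref{virial2}.
\end{proof}

It remains to show that $J$ dominates the error in \eqref{virial2}. The soliton equation implies $J[Q_\omega]=0$, so any such estimate must degenerate as $S_\omega[u]$ approaches $d$.

\begin{proposition}[Coercivity above the soliton]\label{P} Assume \textup{(A1)} and \textup{(A2)}, and let $N\geq1$. There exists $\omega_0\geq1$ such that for all $\omega\geq\omega_0$ and all $u\in\B_\omega$ with $M[u]\le\omega^N$,
\[
J[u]\geq6q\bigl(d-S_\omega[u]\bigr)\qtq{and}J[u]\geq\tfrac12\int h(u)\,dx-\tfrac32d^2.
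\]
\end{proposition}

We postpone the proof to Section~\ref{S:P} and complete the proof of Theorem~\ref{T}. Under the hypotheses of part (ii), $u(t)\in\B_\omega$ and $M[u(t)]\le\omega^N$ for all $t\in(T_-,T_+)$. Put $\delta=6q(d-S_\omega[u_0])>0$. The two estimates of Proposition~\ref{P} give
\[
1+\int h(u(t))\,dx\le1+3d^2+2J[u(t)]\le C_1J[u(t)],\qquad C_1:=2+\tfrac{1+3d^2}{\delta}.
\]
We choose $R$ so that $C_0R^{-1/2}\le(2C_1)^{-1}$. By \eqref{virial2},
\[
\tfrac{d}{dt}\Phi_R[u]\geq\tfrac1{2C_1}\Bigl(1+\int h(u)\,dx\Bigr).
\]
Integrating and using \eqref{bounded}, we arrive at
\begin{equation}\label{final}
\int_{T_-}^{T_+}\Bigl(1+\int h(u(t,x))\,dx\Bigr)\,dt\le2C_1R^{\frac12}M[u_0]^{\frac32}.
\end{equation}
Since $h\geq0$, the lifespan is bounded. By \eqref{f1} and conservation of energy, \eqref{final} also shows that $\|u_x\|_{L^2}^2$ is integrable in time. Lastly, Lemma~\ref{L:LWP} and \eqref{amp} imply that $\sup_xu(t,x)\to\infty$ at both endpoints. This proves Theorem~\ref{T}.

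\begin{proof}[Proof of Corollary~\ref{C}] For (a), choose $N\geq\max\{1,1/\eps\}$, and set $C_\eps=\omega_0/2$ and $\omega=\omega_0(1+M[u_0])^\eps$. Then $M[u_0]\le\omega^N$ and $S_\omega[u_0]<0<d$. In particular, $G_\omega(u_0)$ is negative somewhere, which forces $\sup u_0>q$. Theorem~\ref{T}(ii) now applies.

For (b), the case $\mu=1$ is the soliton itself. The equation for $Q_\omega$ gives
\[
\tfrac{d}{d\mu}S_\omega[\mu Q_\omega]=\int Q_\omega\{\mu f(Q_\omega)-f(\mu Q_\omega)\}\,dx.
\]
On $(0,\infty)$, the function $f(s)/s$ has derivative $s^{-2}g'(s)\geq0$, which is strictly positive at $s=q$. The integral above therefore has the sign of $1-\mu$. Hence $\mu Q_\omega$ satisfies \eqref{below} for all $\mu>0$ with $\mu\neq1$.

We still have to check the mass condition. The function $\gamma(s)/s$ is bounded near $0$, and by \eqref{f2} it is eventually increasing and tends to infinity. For large $\omega$ we thus have $\gamma(s)\le\gamma(q)s/q$ on $[0,q]$, that is, $2G_\omega(s)\geq\omega s^2(1-s/q)$. Therefore
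\[
M[Q_\omega]=2\int_0^q\frac{s^2\,ds}{\sqrt{2G_\omega(s)}}\le\tfrac83q^2\omega^{-\frac12}.
\]
This tends to zero as $\omega\to\infty$, because $\log\omega\sim q^\alpha$. Theorem~\ref{T} with $N=1$ gives the result.
\end{proof}

\begin{remark}\label{Powers} Proposition~\ref{P} is false for $f(s)=s^p$ with $p>5$ even. Fix a nonzero $\phi\geq0$ in $C_c^\infty((0,1))$ and small $\eta>0$. For large $A$, let
\[
v(x)=A\phi(A^2x)+B\phi(-x/\ell),\qquad B=A^{1+\eta},\qquad\ell=\eta^{-1}B^2A^{1-p}.
\]
As $A\to\infty$, the mass stays bounded and $E[v]\to-\infty$. However, $\int vv_x^2\,dx$ is of order $A^{p+\eta}$, while $\int h(v)\,dx=O(A^p)$. Thus $J[v]\to-\infty$. In this example the kinetic energy is located at a far greater height than the potential energy. Assumption (A2) forces these two heights to be comparable.
\end{remark}

\section{Proof of Proposition~\ref{P}}\label{S:P}

For convenience, here is the statement again.

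\begin{prop} Assume \textup{(A1)} and \textup{(A2)}, and let $N\geq1$. There exists $\omega_0\geq1$ such that for all $\omega\geq\omega_0$ and all $u\in\B_\omega$ with $M[u]\le\omega^N$,
\[
J[u]\geq6q\bigl(d-S_\omega[u]\bigr)\qtq{and}J[u]\geq\tfrac12\int h(u)\,dx-\tfrac32d^2.
\]
\end{prop}

\begin{proof} We first reduce to nonnegative functions. Let $v=\max\{u,0\}\in H^1$. Since $G_\omega\geq0$ on $(-\infty,0]$, we have $S_\omega[v]\le S_\omega[u]$. Hence $v\in\B_\omega$, and clearly $M[v]\le M[u]$. Moreover,
\begin{equation}\label{pos}
J[u]=J[v]+\int_{\{u<0\}}\{h(u)+3|u|u_x^2\}\,dx\geq J[v]+\int_{\{u<0\}}h(u)\,dx.
\end{equation}
As $h\geq0$, it suffices to prove both estimates for $v$.

From now on, $v$ is an arbitrary nonnegative element of $\B_\omega$ with $M[v]\le\omega^N$, and we write
\[
H=\sup v,\qquad X=\int F(v)\,dx,\qquad M=M[v].
\]
Since $H>q$, we can make $H$ as large as we wish by increasing $\omega_0$. All such choices below depend only on $f$ and $N$. The condition $S_\omega[v]<d$ reads
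\begin{equation}\label{action}
\int v_x^2\,dx+\omega M<2d+2X.
\end{equation}

Our first claim is that the potential energy is exponentially large, even relative to the mass. That is, for some $c=c(f,N)>0$,
\begin{equation}\label{ONE}
X\geq e^{cH^\alpha}\max\{1,M\}.
\end{equation}

\begin{proof}[Proof of \eqref{ONE}] By \eqref{f2}, $(\sqrt F)'\lesssim H^{\alpha-1}\sqrt F$ on $[H/2,H]$. Also $F(H/2)\le F(H)/4$, because $\gamma$ is nondecreasing. Therefore
\[
H^{1-\alpha}\sqrt{F(H)}\lesssim\int_{H/2}^H\sqrt{F(s)}\,ds\le\int|v_x|\sqrt{F(v)}\,dx\le\|v_x\|_{L^2}X^{\frac12}.
\]
By \eqref{d} we have $d\le H\sqrt{2F(H)}$, so \eqref{action} yields
\[
H^{2-2\alpha}F(H)\lesssim X\bigl(H\sqrt{F(H)}+X\bigr).
\]
It follows that $X\gtrsim H^{1-2\alpha}\sqrt{F(H)}$. By \eqref{f2}, $X\geq e^{c_1H^\alpha}$ for some $c_1>0$. This settles the case $M\le1$.

Now let $1<M\le\omega^N$. Since $\log\omega\sim q^\alpha$, \eqref{d} gives $d\le\omega/4$ for large $\omega$. Then \eqref{action} implies $X\geq\omega M/4$, and hence $M\le(4X/M)^N$. We conclude that
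\[
e^{c_1H^\alpha}\le X=M\cdot(X/M)\le4^N(X/M)^{N+1}.
\]
This gives \eqref{ONE} with $c=c_1/(N+2)$ once $H$ is large.
\end{proof}

Next we show that
\begin{equation}\label{TWO}
\int h(v)\,dx\geq24HX
\end{equation}
and
\begin{equation}\label{THREE}
\int v^2k(v)\,dx\geq7H\int h(v)\,dx.
\end{equation}

\begin{proof}[Proof of \eqref{TWO} and \eqref{THREE}] By \eqref{f2}, we can fix $\theta=\theta(f,N)\in(0,1)$ such that $f(\theta H)\le\frac12e^{cH^\alpha}$ for all large $H$. We may assume $\theta H\geq1$, so that $\gamma(\theta H)\le f(\theta H)$. Both $\gamma$ and $f$ are nondecreasing on $[0,\infty)$, and therefore
\[
F(s)\le f(\theta H)s^2\qtq{and}h(s)\le f(\theta H)s^2\qtq{for}0\le s\le\theta H.
\]
Let $\Omega=\{x:v(x)>\theta H\}$. Using \eqref{ONE}, we find
\begin{equation}\label{low}
\int_{\R\setminus\Omega}F(v)\,dx\le\tfrac12X\qtq{and}\int_{\R\setminus\Omega}h(v)\,dx\le\tfrac12X.
\end{equation}
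By \eqref{f2} and the first bound in \eqref{low},
\[
\int_\Omega h(v)\,dx\gtrsim H^{1+\alpha}\int_\Omega F(v)\,dx\geq\tfrac12H^{1+\alpha}X.
\]
Since $\alpha>0$, the left-hand side exceeds $24HX$ for large $H$. This proves \eqref{TWO}. Together with the second bound in \eqref{low}, it also shows that $\Omega$ carries at least half of $\int h(v)\,dx$. As $k(v)\geq0$, another application of \eqref{f2} gives
\[
\int v^2k(v)\,dx\gtrsim H^{1+\alpha}\int_\Omega h(v)\,dx\geq\tfrac12H^{1+\alpha}\int h(v)\,dx.
\]
For large $H$ this implies \eqref{THREE}.
\end{proof}

The second estimate of the proposition now follows. By \eqref{ONE} we may assume $X\geq H$. Then \eqref{action} and \eqref{TWO} give
\[
3\int vv_x^2\,dx\le6Hd+6HX\le\tfrac32d^2+6H^2+6HX\le\tfrac32d^2+\tfrac12\int h(v)\,dx.
\]

We are left with the first estimate,
\begin{equation}\label{FOUR}
J[v]\geq6q\bigl(d-S_\omega[v]\bigr).
\end{equation}

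\begin{remark} The following analogy guides the proof. For NLS, the right-hand side of the virial identity is the derivative of the energy along mass-preserving dilations, and \cite{BC} exploits a concavity property along that curve. We need a curve that plays the same role for $J$. It is easiest to describe in the mass coordinate $m=\int_{-\infty}^xv^2$, which is also used in \cite{BL, ZLL}: at fixed $m$, one adds a constant $\lambda$ to $1/v$. This lowers the amplitude, so the curve must cross the barrier of Lemma~\ref{L:barrier}. The required concavity comes from \eqref{THREE}.
\end{remark}

\begin{proof}[Proof of \eqref{FOUR}] For $\lambda\geq0$, the map $x\mapsto y=\int_0^x(1+\lambda v)^2$ is a bi-Lipschitz $C^1$ diffeomorphism of $\R$. Define $v_\lambda\in H^1$ by
\[
v_\lambda(y)=z(x),\qtq{where}z=\frac{v}{1+\lambda v}.
\]
Then
\begin{equation}\label{change}
v_\lambda^2\,dy=v^2\,dx,\qquad(\partial_yv_\lambda)^2\,dy=\frac{v_x^2\,dx}{(1+\lambda v)^6},\qquad H_\lambda:=\sup v_\lambda=\frac{H}{1+\lambda H}.
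\end{equation}
In particular, $M[v_\lambda]=M$ and
\[
\sigma(\lambda):=S_\omega[v_\lambda]=\frac12\int\frac{v_x^2}{(1+\lambda v)^6}\,dx+\frac\omega2M-\int v^2\gamma(z)\,dx.
\]
Since $v$ is bounded and $\gamma$ is smooth, we may differentiate under the integral sign. We have $\partial_\lambda z=-z^2$, so by \eqref{ids} and the definition of $k$,
\[
\partial_\lambda\gamma(z)=-\frac{g(z)}{z},\qquad\partial_\lambda^2\gamma(z)=k(z).
\]
Returning to the variable $y$ by means of \eqref{change}, we obtain
\begin{align*}
\sigma'(\lambda)&=\int\{h(v_\lambda)-3v_\lambda(\partial_yv_\lambda)^2\}\,dy=J[v_\lambda],\\
\sigma''(\lambda)&=\int\{21v_\lambda^2(\partial_yv_\lambda)^2-v_\lambda^2k(v_\lambda)\}\,dy.
\end{align*}

At $\lambda_1=q^{-1}-H^{-1}$ we have $H_{\lambda_1}=q$, and so $\sigma(\lambda_1)\geq d$ by Lemma~\ref{L:barrier}. Since $\sigma(0)<d$, there is a smallest $\lambda_*\in(0,\lambda_1]$ with $\sigma(\lambda_*)=d$. For $0\le\lambda<\lambda_*$, the function $v_\lambda$ is a nonnegative element of $\B_\omega$ with mass $M$. Thus \eqref{THREE} applies to $v_\lambda$, and
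\[
\sigma''(\lambda)\le21H_\lambda\int v_\lambda(\partial_yv_\lambda)^2\,dy-7H_\lambda\int h(v_\lambda)\,dy=-\frac{7H}{1+\lambda H}\,\sigma'(\lambda).
\]
This says that $(1+\lambda H)^7\sigma'(\lambda)$ is nonincreasing on $[0,\lambda_*]$. Consequently,
\[
0<d-S_\omega[v]=\int_0^{\lambda_*}\sigma'(\lambda)\,d\lambda\le J[v]\int_0^{\lambda_*}\frac{d\lambda}{(1+\lambda H)^7}.
\]
It follows that $J[v]>0$. The last integral is at most $(6H)^{-1}\le(6q)^{-1}$, which gives \eqref{FOUR}.
\end{proof}

Both estimates of the proposition are now established. \end{proof}

The proof of \eqref{FOUR} used (A2) only through \eqref{THREE}. Moreover, \eqref{THREE} was applied only to nonnegative elements of $\B_\omega$ whose supremum is at most that of $v$. This observation gives our result for powers.

\begin{proof}[Proof of Theorem~\ref{T:power}] Set $H_*=\frac p7\omega^{1/(p-1)}$. We claim that \eqref{THREE} holds for every nonnegative $v\in\B_\omega$ with $H=\sup v\le H_*$.

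First, $\int v^{p+1}\,dx>\omega M[v]$. Otherwise $\mu\mapsto S_\omega[\mu v]$ would be nondecreasing on $[0,1]$, and the choice $\mu=q/H$ would contradict Lemma~\ref{L:barrier}. Since $r\mapsto\log\int v^r\,dx$ is convex, it follows that
\[
\frac{\int v^{p+3}\,dx}{\int v^{p+2}\,dx}\geq\biggl(\frac{\int v^{p+1}\,dx}{\int v^2\,dx}\biggr)^{\frac1{p-1}}>\omega^{\frac1{p-1}}\geq\frac{7H}{p}.
\]
Here $h(s)=\frac{p-1}{p+1}s^{p+2}$ and $s^2k(s)=psh(s)$, so this is \eqref{THREE}.

Suppose now that $\sup_xu(t,x)\le H_*$ for all $t\in[0,T_+)$. By \eqref{amp} and Lemma~\ref{L:LWP}, $T_+=\infty$ and $u$ is bounded in $H^1$ on $[0,\infty)$. In particular, $\int h(u)\,dx$ is bounded. By the claim, \eqref{FOUR} holds for the positive part of $u(t)$, and then \eqref{pos} gives
\[
J[u(t)]\geq6q\bigl(d-S_\omega[u_0]\bigr)>0\qtq{for all}t\geq0.
\]
For large $R$, \eqref{virial2} now bounds $\frac{d}{dt}\Phi_R[u]$ below by a positive constant on $[0,\infty)$. This contradicts \eqref{bounded}.
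\end{proof}

\end{document}
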